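\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mt}{\widetilde{M}}
\DeclareMathOperator{\ison}{IN}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\FK}{FK}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
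\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\title[Stability for aspherical manifolds]{Topological stability for aspherical manifolds with small negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a closed aspherical $n$-manifold whose scalar curvature is at least $-\eps_n$ times the square of its Cheeger constant is homeomorphic to an infranilmanifold. This is an analogue for scalar curvature of Gromov's theorem on almost flat manifolds. No bound on the volume, diameter or Ricci curvature is assumed. The main step is a Margulis lemma for every closed manifold which admits no metric of positive scalar curvature. We combine it with the recent theorem that such a metric forces rational inessentiality.
\end{abstract}
\maketitle

\section{Introduction}

Much of the interest of a curvature condition lies in the topology that it rules out. For scalar curvature the basic example is the theorem of Schoen--Yau \cite{SY} and Gromov--Lawson \cite{GL} that a torus carries no metric of positive scalar curvature. The same was long conjectured for every closed aspherical manifold, and a proof in all dimensions has recently been given in the preprint \cite{OAI}.

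This obstruction comes with a \textit{rigidity} statement. A metric of nonnegative scalar curvature on a closed aspherical manifold is flat, so the manifold is finitely covered by a torus.

The corresponding question of \textit{stability} has two parts. If the scalar curvature is only almost nonnegative, must the metric be almost flat in some weak sense? And which manifolds can occur at all? For stronger notions of curvature the second part has a well known answer. Gromov \cite{Gr78} proved that a manifold whose sectional curvature is small, at the scale of its diameter, is finitely covered by a nilmanifold. Fukaya--Yamaguchi \cite{FY} and Kapovitch--Wilking \cite{KW} proved that the fundamental group is still virtually nilpotent when the sectional, respectively Ricci, curvature is almost nonnegative. Breuillard--Green--Tao \cite{BGT} gave another proof of this using approximate groups.

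These arguments depend on comparison geometry, which is not available for scalar curvature. At an arbitrarily small cost in scalar curvature one can attach other worlds through thin necks, grow long splines, and shorten curves by drawstrings \cite{LNN,KX}. In particular, the diameter is a poor measure of size.

Work on the first part of the question, raised for tori by Gromov \cite{Gr14a}, has dealt with these phenomena in several ways. One may cut them out along a hypersurface of small area. This is how Dong--Song \cite{DS} proved the stability of the Positive Mass Theorem in dimension three, and Wang--Zhang \cite{WZ} in all dimensions. One may instead assume more about the curvature. Tori with a lower Ricci bound are treated in \cite{HKMPR,BX}, and Ammann--Sprouse \cite{AS} characterize nilmanifolds by small Dirac eigenvalues under a two-sided sectional bound. Lee--Naber--Neumayer \cite{LNN} assume that the entropy is almost Euclidean.

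Bryden--Chen \cite{BC} took a middle course. They exclude other worlds by a lower bound on the Cheeger constant $\ison_1(g)$ and cut out the remaining bad regions. With further bounds on the volume, the stable systoles and a covering constant, they obtain stability for the three-torus.

In this paper we keep only the bound on the Cheeger constant, and we answer the second part of the question in every dimension. The main step is the following Margulis lemma for scalar curvature.

\begin{theorem}\label{thm:decomposition}
For each $n\geq3$ there are $\eps_n,C_n>0$ with the following property. Let $0<\eps\leq\eps_n$ and $\Lambda>0$, and let $(M^n,g)$ be a closed connected Riemannian manifold such that
\begin{enumerate}
\item $M$ admits no metric of positive scalar curvature;
\item $\ison_1(g)\geq\Lambda$;
\item $R_g\geq-\eps\Lambda^2$.
\end{enumerate}
Then there are a connected open set $\Omega$ and a compact domain $Z$, both with smooth boundary and with $\Omega^c\subset\operatorname{int}Z$, such that
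\begin{enumerate}
\item[(a)] $|Z|_g+\Lambda^{-1}|\partial\Omega|_g\leq C_n\eps^{1/48}|M|_g$;
\item[(b)] the image of $\pi_1(\Omega)$ in $\pi_1(M)$ is virtually nilpotent;
\item[(c)] $Z$ carries a metric, conformal to $g$, with positive scalar curvature and strictly mean convex boundary.
\end{enumerate}
\end{theorem}

By \cite{OAI}, the piece $Z$ cannot contribute to the fundamental class. This gives the next two theorems.

\begin{theorem}\label{thm:aspherical}
For each $n\geq3$ there is an $\eps_n>0$ such that the following holds. If a closed connected aspherical $n$-manifold $M$ carries a metric with
\begin{equation}\label{eq:pinching}
R_g\geq-\eps_n\ison_1(g)^2,
\end{equation}
then $\pi_1(M)$ is virtually nilpotent and $M$ is homeomorphic to an infranilmanifold.
\end{theorem}

\begin{theorem}\label{thm:essential}
Let $M^n$, $n\geq3$, be any closed connected oriented manifold with a metric satisfying \eqref{eq:pinching}. Then $\Gamma=\pi_1(M)$ has a virtually nilpotent subgroup $\Gamma_0$ such that the class of $M$ in $H_n(\Gamma;\Q)$ lies in the image of $H_n(\Gamma_0;\Q)$.
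\end{theorem}

The conclusion of Theorem \ref{thm:aspherical} cannot be improved to flatness. Every infranilmanifold has metrics of diameter one and arbitrarily small sectional curvature, and their Cheeger constants are bounded below in terms of $n$. For all other aspherical manifolds we obtain a universal isoperimetric inequality.

\begin{corollary}
Let $M^n$, $n\geq3$, be a closed connected aspherical manifold which is not homeomorphic to an infranilmanifold. Then every metric on $M$ satisfies
\[
\ison_1(g)^2\leq\eps_n^{-1}\max_M R_g^-.
\]
\end{corollary}

The corollary applies, for instance, to Sol manifolds and to products of hyperbolic manifolds with tori. These have metrics of unit volume with arbitrarily small curvature, so no inequality between scalar curvature and volume alone can detect them.

The proof of Theorem \ref{thm:decomposition} has three steps. In Section \ref{sec:L1} we use a Ricci flow with a bounded forcing term to replace $g$ by a bi-Lipschitz metric whose Bakry--\'Emery Ricci tensor is small in $L^1$. This is where hypothesis (1) is used. In Section \ref{sec:hessian} we show that such a weak bound still gives a Bochner inequality on the universal cover. In Section \ref{sec:nilpotent} we deduce a doubling property for the Faber--Krahn profile of the cover, which produces an approximate group.

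Our conclusions are topological. We allow collapse and do not claim that $g$ is close to a model metric, and unlike \cite{BC} we need a pointwise bound on $R_g^-$. Theorem \ref{thm:decomposition} does not depend on the preprint \cite{OAI}. Theorems \ref{thm:aspherical} and \ref{thm:essential} do, except in the cases described in Remark \ref{rem:spin}.

\section{Background}

\begin{notation}
The letters $C$ and $c$ denote positive constants depending only on $n$, which may change from line to line. We write $|\cdot|$ for volumes and areas. The volume measure of $(M,g)$, normalized to have total mass one, is $\mu=\mu_g$. Its lift to a covering space is denoted by the same letter.
\end{notation}

\subsection{Isoperimetric constants}
\begin{definition}
The Cheeger constant of a closed Riemannian manifold is
\[
\ison_1(g)=\inf_{E\subset M}\frac{|\partial E|}{\min\{|E|,|E^c|\}}.
\]
\end{definition}

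\begin{lemma}\label{lem:cheeger}
Suppose that $\ison_1(g)\geq1$.
\begin{enumerate}
\item If $F\geq0$ and $\int F^2d\mu=1$, then $\int(F-1)^2d\mu\leq8\int|\nabla F|^2d\mu$.
\item If $E$ is a smooth open set with $|\partial E|<|E|$, then some component $\Omega$ of $E$ satisfies $|\Omega^c|\leq|\partial E|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar F\in[0,1]$ be the mean of $F$. Then $\int(F-1)^2d\mu=2(1-\bar F)\leq2(1-\bar F^2)$, and (1) follows from Cheeger's inequality $\lambda_1\geq\frac14$. If every component of $E$ had volume at most $\frac12|M|$, then summing over components would give $|E|\leq|\partial E|$. So some component has larger volume, and it satisfies (2).
\end{proof}

\subsection{Lowest eigenvalues and Ricci flow}
\begin{definition}
For $a\in[2,4]$ let
\[
\lambda_a(g)=\inf\Bigl\{\int_M\bigl(a|\nabla\phi|^2+R_g\phi^2\bigr)dV_g:\int_M\phi^2dV_g=1\Bigr\}.
\]
With $\phi$ the positive minimizer and $\rho=\phi^2$, we set
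\[
\G=\rho\Ric-\nabla^2\rho+a\,d\phi\otimes d\phi+\bigl(1-\tfrac a4\bigr)(\Delta\rho)\,g.
\]
\end{definition}

\begin{lemma}\label{lem:lambda}
Let $n\geq3$. Along a smooth path $(g_t,a(t))$ we have
\begin{equation}\label{eq:variation}
\frac{d}{dt}\lambda_a(g_t)=-\int_M\langle\G,\dot g\rangle dV+\dot a\int_M|\nabla\phi|^2dV.
\end{equation}
The first term on the right is nonnegative when $\dot g=-2\Ric+\mathcal L_Wg$ for a vector field $W$. Moreover,
\begin{equation}\label{eq:trace}
\tr\G=\lambda_a\rho+b\,\Delta\rho,\qquad b=\tfrac a2-1+n\bigl(1-\tfrac a4\bigr)\geq1.
\end{equation}
If $M$ admits no metric of positive scalar curvature, then $\lambda_a(g)\leq0$ for every $g$.
\end{lemma}
\begin{proof}
The eigenvalue equation can be written as $a|\nabla\phi|^2+(R-\lambda_a)\rho=\frac a2\Delta\rho$. This gives \eqref{eq:trace}. Together with $\dot R=-\Delta\tr\dot g+\dive\dive\dot g-\langle\Ric,\dot g\rangle$, it also gives \eqref{eq:variation}. The lowest eigenvalue of $-\Delta+kR$ is nondecreasing along Ricci flow for $k=\frac14$ by Perelman \cite{Per}, and for all $k\geq\frac14$ by Cao \cite{Cao} and Li \cite{Li}. It is also invariant under diffeomorphisms, which proves the second assertion. Finally, $a<4(n-1)/(n-2)$, so if $\lambda_a(g)>0$ then the conformal Laplacian of $g$ is positive.
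\end{proof}

\subsection{Functions on the universal cover}
Let $\Gamma=\pi_1(M)$ act on the universal cover $\Mt$, and write $\gamma\Phi=\Phi\circ\gamma^{-1}$.
\begin{notation}
For a function or tensor $\Phi$ on $\Mt$ we put
\[
[\Phi](y)=\Bigl(\sum_{\gamma\in\Gamma}|\Phi(\gamma y)|^2\Bigr)^{1/2},
\]
which we regard as a function on $M$. Thus $\int_{\Mt}|\Phi|^2=\int_M[\Phi]^2$.
\end{notation}
Locally on $M$, a function $\Phi$ on $\Mt$ is a map into $\ell^2(\Gamma)$. The norm and the projection to the unit ball are $1$-Lipschitz on $\ell^2(\Gamma)$, so
\begin{equation}\label{eq:retraction}
|\nabla[\Phi]|\leq[\nabla\Phi],\qquad\Bigl[\nabla\frac{\Phi}{\max\{1,[\Phi]\}}\Bigr]\leq[\nabla\Phi].
\end{equation}

\subsection{Approximate groups}
The multiplicative energy $E(A,B)$ of two finite subsets of a group is the number of solutions of $ab=a'b'$ with $a,a'\in A$ and $b,b'\in B$.

\begin{theorem}[Tao \cite{Tao}, Breuillard--Green--Tao \cite{BGT}]\label{thm:BGT}
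For each $K\geq1$ there is a $c_K>0$ with the following property. If $A$ and $B$ are finite nonempty subsets of a group and $E(A,B)\geq K^{-1}(|A||B|)^{3/2}$, then some left coset of a virtually nilpotent subgroup contains at least $c_K|A|$ elements of $A$.
\end{theorem}

This is the combination of two results. By the noncommutative Balog--Szemer\'edi--Gowers theorem \cite[Theorem 5.4]{Tao}, a definite proportion of $A$ lies in a left translate of a $K'$-approximate group, where $K'$ depends only on $K$. By \cite[Theorem 1.6]{BGT}, such a group is covered by boundedly many left cosets of a virtually nilpotent subgroup. We know no explicit value for $c_K$, and hence none for $\eps_n$.

\subsection{Obstructions to positive scalar curvature}
The next two results are used only in the proofs of Theorems \ref{thm:aspherical} and \ref{thm:essential}.

\begin{theorem}[{Gromov--Lawson \cite[Theorem 5.7]{GL}}]\label{thm:double}
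If a compact manifold has a metric of positive scalar curvature with strictly mean convex boundary, then its double has a metric of positive scalar curvature.
\end{theorem}

\begin{theorem}[\cite{OAI}]\label{thm:inessential}
If a closed connected oriented manifold $N^n$ has a metric of positive scalar curvature, then the classifying map sends $[N]$ to zero in $H_n(\pi_1(N);\Q)$.
\end{theorem}

It follows that every map from such an $N$ to an aspherical complex sends its rational fundamental class to zero.

\section{Scalar curvature bounds and $L^1$ estimates}\label{sec:L1}

In this section we trade the bound on the scalar curvature for a bound on the whole Ricci tensor. For a function $f$ we write $\Ric_f=\Ric+\nabla^2f$.

\begin{theorem}\label{thm:L1}
Let $M^n$, $n\geq3$, be a closed connected manifold which admits no metric of positive scalar curvature. Suppose that $R_g\geq-\eps$ with $\eps>0$. Then there are a smooth metric $g'$ with $\frac12g\leq g'\leq2g$ and a smooth function $f$ with $\int e^{-f}d\mu_{g'}=1$ such that, with respect to $g'$,
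\[
\int_M\bigl(|\Ric_f|+|\nabla f|^2\bigr)e^{-f}d\mu_{g'}\leq C\eps.
\]
\end{theorem}

If $\G$ is large in $L^1$, then a bounded change of the metric increases $\lambda_a$ at a definite rate. The difficulty is to continue this for a definite time. We achieve it by adding a small multiple of the Ricci--DeTurck flow, which keeps the metric regular and does not decrease $\lambda_a$. The use of this flow near a fixed metric follows Bamler \cite{Bam}.

\begin{definition}
A \textit{control} is a piecewise constant map $h$ from $[0,1]$ to the smooth symmetric $2$-tensors on $M$ with $|h|_g\leq1$. Its \textit{trajectory} is the solution of
\begin{equation}\label{eq:flow}
\partial_tg_t=s\bigl(-2\Ric(g_t)+\mathcal L_Wg_t\bigr)+\delta h(t),\qquad g_0=g.
\end{equation}
Here $W$ is the DeTurck vector field of $g_t$ relative to $g$, and $s$ and $\delta$ are the constants in the next lemma.
\end{definition}

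\begin{lemma}\label{lem:flow}
There is a $\delta=\delta(n)\in(0,\frac1{10})$ with the following property. For every closed $(M^n,g)$ there are $s>0$ and $C_g<\infty$ such that the trajectory of every control exists on $[0,1]$, is smooth on each interval where $h$ is constant, and satisfies
\[
|g_t-g|_g\leq2\delta,\qquad\|g_t\|_{C^{1,1/2}}\leq C_g,\qquad\|g_t-g_{t'}\|_{C^1}\leq C_g|t-t'|^{1/4}.
\]
\end{lemma}

The proof is in Section \ref{app:flow}.

\begin{proof}[Proof of Theorem \ref{thm:L1}]
Let $\K$ be the closure, in $C^1\times[2,4]$, of the set of pairs $(g_t,2+2t)$, where $g_t$ ranges over all trajectories and $t$ over $[0,1]$. By Lemma \ref{lem:flow}, $\K$ is compact and its metrics are bounded in $C^{1,1/2}$.

In coordinates, the Ricci tensor is a sum of derivatives of terms linear in $\partial g$ and of terms quadratic in $\partial g$. After one integration by parts, the quadratic form defining $\lambda_a$ therefore makes sense at every point of $\K$. Its eigenvalue equation is in divergence form with uniformly H\"older coefficients. By \cite[Chapter 8]{GT} the lowest eigenvalue is simple, and $\phi$ is positive and uniformly bounded in $C^{1,1/2}$. Hence $\lambda_a$ and $\phi\in C^1$ depend continuously on the point of $\K$. It follows that $\G$ is defined as a distribution, that \eqref{eq:trace} persists, and that for each smooth tensor $h$ the function
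\[
\mathcal D_h=-\delta\int_M\langle\G,h\rangle dV+2\int_M|\nabla\phi|^2dV
\]
is continuous on $\K$. By Lemma \ref{lem:lambda} we have $\lambda_a\leq0$ on $\K$, and along any trajectory
\begin{equation}\label{eq:gain}
\frac{d}{dt}\lambda_{2+2t}(g_t)\geq\mathcal D_{h(t)}.
\end{equation}

Let $\K_0\subset\K$ be the compact set where $\lambda_a\geq-\eps$. It contains $(g,2)$. We claim that at some point of $\K_0$ we have
\begin{equation}\label{eq:critical}
\mathcal D_h\leq2\eps\quad\text{for all smooth $h$ with }|h|_g\leq1.
\end{equation}
If not, then $\K_0$ is covered by finitely many open subsets of $\K$, on each of which one fixed $h$ satisfies $\mathcal D_h>2\eps$. The trajectories are equicontinuous. So there is an integer $N$ such that a trajectory which is in $\K_0$ at time $j/N$ stays, until time $(j+1)/N$, in one of these sets. The set can be chosen to depend only on the position at time $j/N$. Use the corresponding $h$ as the control on this interval. By \eqref{eq:gain} the trajectory is again in $\K_0$ at time $(j+1)/N$. After $N$ steps we obtain $\lambda_4(g_1)\geq-\eps+2\eps>0$, a contradiction.

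Let $(g',a)\in\K_0$ satisfy \eqref{eq:critical}. Taking $h=0$ gives $\int|\nabla\phi|^2dV\leq\eps$. Taking general $h$ shows that $\G$ is a measure of total variation at most $C\eps$. Since $|\lambda_a|\leq\eps$, \eqref{eq:trace} gives the same bound for $\Delta\rho$, and hence for $\rho\Ric-\nabla^2\rho$.

It remains to smooth the $C^1$ pair $w=(g',\rho)$. In coordinates, $\rho\Ric-\nabla^2\rho$ has the form $A(w)\partial^2w+B(w)(\partial w,\partial w)$ with $A$ and $B$ smooth. Mollify $w$ at scale $r$ in finitely many charts. By Friedrichs' commutator lemma, this expression commutes with mollification up to an error which tends to zero uniformly as $r\to0$. The mollifications in overlapping charts differ by $O(r)$ in $C^0$ and by $o(1)$ in $C^1$, and their second derivatives are $o(1/r)$. So patching them with a partition of unity adds only another error of the same kind.

For small $r$, after normalizing $\rho$, we obtain a smooth pair with $\frac12g\leq g'\leq2g$ and
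\[
\int_M\bigl(|\rho\Ric-\nabla^2\rho|+|\nabla\sqrt\rho|^2\bigr)dV_{g'}\leq C\eps.
\]
Define $f$ by $e^{-f}d\mu_{g'}=\rho\,dV_{g'}$. The theorem follows from the identities $\rho|\nabla f|^2=4|\nabla\sqrt\rho|^2$ and $\rho\Ric_f=\rho\Ric-\nabla^2\rho+\rho\,df\otimes df$.
\end{proof}

\section{From $L^1$ bounds to Hessian bounds}\label{sec:hessian}

In this section and the next, $(M^n,g)$ is closed and connected, $f$ is smooth, $\m=e^{-f}\mu$ is a probability measure, and
\begin{equation}\label{eq:standing}
\int_M\bigl(|\Ric_f|+|\nabla f|^2\bigr)d\m\leq\eps,\qquad0<\eps\leq1.
\end{equation}

\begin{notation}
We write $\dive_fX=\dive X-\langle\nabla f,X\rangle$ and $L=\dive_f\nabla$. The norm of $L^2(\Mt,\m)$ is $\|\cdot\|$, and $\E(\Phi)=\|\nabla\Phi\|^2$.
\end{notation}

Bochner's formula cannot be applied directly, because $\Ric_f$ is small only in $L^1$ and gradients may be large where it concentrates. We avoid this by solving an equation whose flux is bounded. Minimal graphs play a similar role in \cite{WZ}. The argument is a scalar one, so we first combine all translates of a function on $\Mt$ into one function, using random signs.

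\begin{lemma}\label{lem:hessian}
Suppose that $\Phi\in W^{1,2}(\Mt)$ satisfies $[\Phi]\leq1$ and $[L\Phi]\leq3$. Then there is a vector field $X\in W^{1,2}(\Mt)$ such that
\[
\|X-\nabla\Phi\|\leq C\eps^{1/12},\qquad\|\nabla X\|\leq\|L\Phi\|+C\eps^{1/12}.
\]
\end{lemma}
\begin{proof}
Let $\sigma=(\sigma_\gamma)_{\gamma\in\Gamma}$ be independent uniform random signs, and let $\Gamma$ act by $(\gamma\sigma)_{\gamma'}=\sigma_{\gamma^{-1}\gamma'}$. Call a function or tensor $u(y,\sigma)$ \textit{stationary} if it is invariant under the diagonal action of $\Gamma$. For a stationary function, $\Ex u$ descends to $M$. We write $\langle u\rangle=\int_M\Ex u\,d\m$, and $\|u\|^2=\langle|u|^2\rangle$ for stationary functions and tensors. The map
\[
\varphi\longmapsto\varphi^\sigma=\sum_\gamma\sigma_\gamma\,\gamma\varphi
\]
is an isometry from $L^2(\Mt,\m)$ into the stationary functions, and likewise for tensors. Its adjoint is $u\mapsto\Ex(\sigma_eu)$, which is therefore a contraction and a left inverse. Both maps commute with $\nabla$.

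Put $K=\eps^{-1/4}$ and $T=K^{1/3}$, so that $T^{-1}=(T/K)^{1/2}=\eps^{1/12}$. Let $b=(\Phi-L\Phi)^\sigma$, and let $b_T$ be its truncation at $\pm T$. Since $\Ex b^4\leq3[\Phi-L\Phi]^4\leq C$, we have $\|b-b_T\|\leq C/T$. Let $v$ minimize
\[
I(w)=\tfrac12\bigl\langle|\nabla w|^2+(w-b_T)^2\bigr\rangle
\]
among stationary $W^{1,2}$ functions. Then $(1-L)v=b_T$ while $(1-L)\Phi^\sigma=b$, so
\begin{equation}\label{eq:v}
\|v-\Phi^\sigma\|_{W^{1,2}}\leq C/T.
\end{equation}

For $\nu\in(0,1)$ let $\mathcal H(\xi)$ be the convex radial function with $\mathcal H(0)=0$ and
\[
\mathcal H'(\xi)=\xi\quad\text{if }|\xi|\leq K,\qquad\mathcal H'(\xi)=\bigl(K+\nu(|\xi|-K)\bigr)\frac{\xi}{|\xi|}\quad\text{if }|\xi|>K.
\]
Thus $\frac\nu2|\xi|^2\leq\mathcal H(\xi)\leq\frac12|\xi|^2$. Let $u$ minimize $\langle\mathcal H(\nabla u)+\frac12(u-b_T)^2\rangle$ among stationary $W^{1,2}$ functions. The minimum is at most $I(v)\leq C$, and truncation shows that $|u|\leq T$. For almost every $\sigma$ the vector field $A=\mathcal H'(\nabla u)$ satisfies $\dive_fA=u-b_T$ weakly on $\Mt$. The map $\mathcal H'$ is Lipschitz and strongly monotone. So the interior $W^{2,2}$ estimate, integrated over $\sigma$, shows that $\nabla u$ and $A$ are stationary $W^{1,2}$ fields.

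Every smooth vector field satisfies
\[
\dive_f\bigl(\nabla_AA-A\dive_fA\bigr)=\tr(\nabla A\circ\nabla A)+\Ric_f(A,A)-(\dive_fA)^2.
\]
We take expectations and integrate over $M$. By mollification the resulting identity extends to stationary $W^{1,2}$ fields, so
\[
\bigl\langle\tr(\nabla A\circ\nabla A)\bigr\rangle=\|u-b_T\|^2-\bigl\langle\Ric_f(A,A)\bigr\rangle.
\]
Almost everywhere on $\{|\nabla u|\leq K\}$ the integrand on the left equals $|\nabla^2u|^2$. Elsewhere it is nonnegative, because $\nabla A=\mathcal H''\nabla^2u$ is the product of a positive symmetric matrix and a symmetric one. Next, $|A|\leq K+\nu|\nabla u|$ and $\nu\|\nabla u\|^2\leq C$. Hence
\[
\bigl|\langle\Ric_f(A,A)\rangle\bigr|\leq2K^2\eps+C\nu\sup|\Ric_f|.
\]
We fix $\nu$ so small that this is at most $3\eps^{1/2}$, and obtain
\begin{equation}\label{eq:truncated}
\bigl\langle|\nabla^2u|^2\,1_{\{|\nabla u|\leq K\}}\bigr\rangle\leq\|u-b_T\|^2+3\eps^{1/2}\leq C.
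\end{equation}

We now compare $u$ with $v$. Let $\chi=\min\{1,(K/|\nabla u|-1)_+\}$, which is one where $|\nabla u|\leq K/2$ and zero where $|\nabla u|\geq K$. By \eqref{eq:truncated} we have $\|\nabla\chi\|\leq C/K$, and the bound on $\langle\mathcal H(\nabla u)\rangle$ gives $\|1-\chi\|\leq C/K$. So $w=\chi u$ satisfies
\[
\|w-u\|+\|\nabla w-\chi\nabla u\|\leq CT/K.
\]
Since $\frac12|\chi\nabla u|^2\leq\mathcal H(\nabla u)$, it follows that $I(w)\leq I(v)+CT/K$. But $I(w)-I(v)=\frac12\|w-v\|_{W^{1,2}}^2$. Together with \eqref{eq:v} this gives
\[
\|u-\Phi^\sigma\|+\|\chi\nabla u-\nabla\Phi^\sigma\|\leq C\eps^{1/12}.
\]
In particular $\|u-b_T\|\leq\|L\Phi\|+C\eps^{1/12}$.

The field $\chi\nabla u$ is obtained from $\nabla u$ by the radial map with profile $\min\{r,(K-r)_+\}$. This map is $1$-Lipschitz and vanishes for $r\geq K$. Therefore \eqref{eq:truncated} gives $\|\nabla(\chi\nabla u)\|\leq\|L\Phi\|+C\eps^{1/12}$, and we may take $X=\Ex(\sigma_e\chi\nabla u)$.
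\end{proof}

The next lemma is where the finite dimension of $M$ enters.

\begin{lemma}\label{lem:dimension}
Suppose that $\Phi\in W^{1,2}(\Mt)$ is positive, that $[\Phi]\leq1$, and that $-L\Phi=P\Phi$ for a function $P$ with $|P|\leq3$. Then
\[
\frac4n\,\E(\Phi)^2\leq\int_{\Mt}\bigl(P^2\Phi^2-P|\nabla\Phi|^2\bigr)d\m+C\eps^{1/12}.
\]
\end{lemma}
\begin{proof}
Elliptic regularity shows that $\Phi$ is $C^1$, and testing the equation with $\Phi$ gives $\E(\Phi)\leq3$. Let $X$ be as in Lemma \ref{lem:hessian} and put $B=\Phi\nabla(X/\Phi)$. For compactly supported $X$, testing the equation with $|X|^2/\Phi$ gives $\|B\|^2=\int(|\nabla X|^2-P|X|^2)d\m$. By approximation and Fatou's lemma, our $X$ satisfies
\[
\|B\|^2\leq\int_{\Mt}\bigl(|\nabla X|^2-P|X|^2\bigr)d\m\leq\int_{\Mt}\bigl(P^2\Phi^2-P|\nabla\Phi|^2\bigr)d\m+C\eps^{1/12}.
\]
On the other hand, integration by parts gives
\[
\int_{\Mt}\Phi\tr B\,d\m=-2\int_{\Mt}\langle X,\nabla\Phi\rangle d\m+\int_{\Mt}\Phi\langle X,\nabla f\rangle d\m.
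\]
Since $[\Phi]\leq1$, the last term is at most $\eps^{1/2}\|X\|$ in absolute value, and the left side is at most $\sqrt n\|B\|$ in absolute value. So $2\E(\Phi)\leq\sqrt n\|B\|+C\eps^{1/12}$. Squaring gives the result.
\end{proof}

We apply this to the minimizers of the following functionals.

\begin{definition}
Let $S$ be a smooth function on $[0,\infty)$ with $S(0)=0$ and $0\leq S'\leq1$. For $\Phi\in W^{1,2}(\Mt)$ we set
\[
\J_S(\Phi)=\E(\Phi)+\frac12\int_M\bigl(1-[\Phi]^2\bigr)^2d\m+\int_{\Mt}S(\Phi^2)\,d\m.
\]
\end{definition}

\begin{lemma}\label{lem:minimizer}
Suppose that $|sS''(s)|\leq\beta$ for all $s$. Then $\J_S$ has a minimizing sequence consisting of $C^1$ functions $\Phi\geq0$ with $[\Phi]\leq1$ and
\[
\E(\Phi)\leq C\bigl(\beta+\eps^{1/24}\bigr).
\]
\end{lemma}
\begin{proof}
Fix $o\in\Mt$, put $w_r=\min\{1,\dist(o,\cdot)/r\}$, and minimize $\J_S(\Phi)+2\int w_r\Phi^2d\m$. By \eqref{eq:retraction} we may choose a minimizing sequence with $\Phi\geq0$ and $[\Phi]\leq1$. After expanding the square, the only term without a sign is $\int(2w_r-1)\Phi^2d\m$, and its coefficient is positive outside a compact set. Local compactness and Fatou's lemma therefore give a minimizer $\Phi_r\geq0$ with $[\Phi_r]\leq1$. As $r\to\infty$ we have $\J_S(\Phi_r)\to\inf\J_S$, since $\int w_r\Phi^2d\m\to0$ for each fixed $\Phi$.

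The minimizer $\Phi=\Phi_r$ solves $-L\Phi=P\Phi$, where
\[
P=1-[\Phi]^2-S'(\Phi^2)-2w_r,\qquad|P|\leq3.
\]
So $\Phi$ is $C^1$, and it is either zero or positive. The function $P\Phi$ lies in $W^{1,2}$, and testing the equation with it gives
\begin{align*}
\int_{\Mt}\bigl(P^2\Phi^2-P|\nabla\Phi|^2\bigr)d\m&=\int_{\Mt}\Phi\langle\nabla\Phi,\nabla P\rangle d\m\\
&\leq-\frac12\int_M\bigl|\nabla[\Phi]^2\bigr|^2d\m+2\beta\,\E(\Phi)+\frac Cr.
\end{align*}
For large $r$, Lemma \ref{lem:dimension} now yields $\frac4n\E(\Phi)^2\leq2\beta\E(\Phi)+C\eps^{1/12}$.
\end{proof}

The first consequence is that $\Mt$ carries functions of very small energy. For spin manifolds there are sharp results of a similar kind for the bottom of the spectrum; see \cite{Dav}.

\begin{corollary}\label{cor:start}
We have $\inf\J_0\leq C\eps^{1/24}$.
\end{corollary}
\begin{proof}
For $\tau\geq1$, the metric $\tau g$ with the same function $f$ satisfies \eqref{eq:standing} with $\eps/\tau$ in place of $\eps$. The infimum of its functional $\J_0$ is
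\[
d(\tau)=\inf_\Phi\Bigl\{\tau^{-1}\E(\Phi)+\frac12\int_M\bigl(1-[\Phi]^2\bigr)^2d\m\Bigr\}.
\]
By Lemma \ref{lem:minimizer}, $d(2\tau)$ is approached by functions with $(2\tau)^{-1}\E(\Phi)\leq C(\eps/\tau)^{1/24}$. Using them as competitors for $d(\tau)$ gives
\[
d(\tau)\leq d(2\tau)+C(\eps/\tau)^{1/24}.
\]
There is a smooth compactly supported $\Phi$ with $[\Phi]\equiv1$, so $d(\tau)\to0$ as $\tau\to\infty$. Summing over $\tau=1,2,4,\dots$ proves the corollary.
\end{proof}

\section{Approximation by nilpotent groups}\label{sec:nilpotent}

We keep the assumption \eqref{eq:standing}, and suppose in addition that $\ison_1(g)\geq1$. We first remove the weight $f$.

\begin{notation}
The norm of $L^2(\Mt,\mu)$ is $\|\cdot\|_0$, and $\E_0(\Psi)=\|\nabla\Psi\|_0^2$. We write $\phi=e^{-f/2}$, so that $\m=\phi^2\mu$.
\end{notation}

By \eqref{eq:standing} and Lemma \ref{lem:cheeger} we have $\int|\nabla\phi|^2d\mu\leq\eps$ and $\int(\phi-1)^2d\mu\leq8\eps$. Hence, if $[\Phi]\leq1$ and $[\Psi]\leq1$, then
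\begin{gather}
\E_0\bigl(\min\{\phi,1\}\Phi\bigr)\leq2\E(\Phi)+2\eps,\qquad\bigl\|\min\{\phi,1\}\Phi\bigr\|_0^2\geq\|\Phi\|^2-C\eps^{1/2},\label{eq:down}\\
\E\bigl(\Psi/\max\{\phi,1\}\bigr)\leq2\E_0(\Psi)+2\eps.\label{eq:up}
\end{gather}

\begin{definition}
The \textit{Faber--Krahn profile} of $\Mt$ is
\[
\FK(V)=\inf\frac{\E_0(\Psi)}{\|\Psi\|_0^2},
\]
where $\Psi\neq0$ ranges over compactly supported Lipschitz functions with $\mu(\{\Psi\neq0\})\leq V$.
\end{definition}

By using cutoff functions, we may also test with locally Lipschitz functions in $W^{1,2}$. Suppose that $\FK(V)<\theta$, and take a test function with $\|\Psi\|_0=1$ and $\E_0(\Psi)<\theta$. Replace it by $|\Psi|/\max\{1,[\Psi]\}$. By \eqref{eq:retraction} and Lemma \ref{lem:cheeger}, the new function satisfies
\begin{equation}\label{eq:normalized}
\begin{gathered}
\Psi\geq0,\qquad\mu(\{\Psi>0\})\leq V,\qquad\E_0(\Psi)\leq\theta,\\
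[\Psi]\leq1,\qquad\int_M(1-[\Psi])^2d\mu\leq8\theta.
\end{gathered}
\end{equation}
In particular $\FK(V)\geq\frac1{16}$ when $V\leq\frac12$, since $[\Psi]$ then vanishes on half of $M$.

The following lemma takes the place of the Bishop--Gromov inequality.

\begin{lemma}\label{lem:doubling}
There are constants $K$, $C_0$ and $\eps_0>0$, depending only on $n$, with the following property. If $\eps\leq\eps_0$ and $\theta=C_0\eps^{1/24}$, then for some $V>0$ we have
\[
\FK(V)<\theta,\qquad\FK(V/K)\geq10^4\theta.
\]
\end{lemma}
\begin{proof}
We will choose, in this order, a constant $B\geq1$, then $K$, then $C_0\geq1$, and finally $\eps_0$. By Corollary \ref{cor:start} and \eqref{eq:down} we have $\inf_V\FK(V)\leq C\eps^{1/24}$, which is less than $\theta$ if $C_0$ is large. Since $\theta<\frac1{16}$ for small $\eps_0$, there is a $V$ with
\[
\FK(V)<\theta\leq\FK(V/2).
\]
Suppose, for a contradiction, that $\FK(V/K)<10^4\theta$. Let $\Psi$ be as in \eqref{eq:normalized}, with $V/K$ and $10^4\theta$ in place of $V$ and $\theta$.

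Put $s_2=K/(BV)$ and $s_1=s_2/\sqrt K$. Choose $S$ so that $S'$ is nonincreasing, equals $B\theta$ on $[0,s_1]$, vanishes on $[s_2,\infty)$, and satisfies
\[
|sS''(s)|\leq4B\theta/\log K.
\]
We take $\eps_0$ small enough that $B\theta\leq1$.

Let us estimate $\J_S$ at $\Phi_0=\Psi/\max\{\phi,1\}$. Its first term is at most $C\theta$ by \eqref{eq:up}. So is the second, because $\phi(1-[\Phi_0])\leq|\phi-1|+(1-[\Psi])$. For the third we use $S(s)\leq B\theta\min\{s,s_2\}$. The region over $\{\phi\leq2\}$ contributes at most $4B\theta s_2V/K=4\theta$, and the rest contributes at most $\mu(\{\phi>2\})\leq8\eps$. Thus $\inf\J_S\leq C_1\theta$, where $C_1\geq1$ does not depend on $B$, $K$ or $C_0$. We fix $B=16C_1$.

By Lemma \ref{lem:minimizer} there is a $\Phi\geq0$ with $[\Phi]\leq1$, $\J_S(\Phi)\leq2C_1\theta$ and
\begin{equation}\label{eq:small}
\E(\Phi)\leq C\Bigl(\frac{B\theta}{\log K}+\eps^{1/24}\Bigr).
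\end{equation}
The second and third terms of $\J_S$ show that
\[
\|\Phi\|^2\geq1-2(C_1\theta)^{1/2},\qquad\int_{\{\Phi^2\leq s_1\}}\Phi^2d\m\leq\frac18.
\]
Put $\Psi_1=\min\{\phi,1\}\Phi$ and $\Psi_2=(\Psi_1-\frac14\sqrt{s_1})_+$. On the set where $\phi\geq\frac12$ and $\Phi^2>s_1$ we have $\Psi_2\geq\frac12\Psi_1$. Off this set the integral of $\Psi_1^2$ is at most $\frac18+32\eps$. So \eqref{eq:down} gives $\|\Psi_2\|_0^2\geq\frac18$ when $\eps_0$ is small. By Chebyshev's inequality,
\[
\mu(\{\Psi_2>0\})\leq16/s_1\leq V/2
\]
provided that $\sqrt K\geq32B$. Therefore \eqref{eq:down} and \eqref{eq:small} give
\[
\theta\leq\FK(V/2)\leq16\bigl(\E(\Phi)+\eps\bigr)\leq C\Bigl(\frac B{\log K}+\frac1{C_0}\Bigr)\theta.
\]
This is impossible if $K$ and $C_0$ are large.
\end{proof}

We now intersect the support of a nearly optimal function with its translates. The intersections again support functions of small energy, so by Lemma \ref{lem:doubling} they cannot be much smaller. This is modeled on a device of Katz--Koester \cite{KK} from additive combinatorics.

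\begin{lemma}\label{lem:coset}
Let $\theta$ and $V$ be as in Lemma \ref{lem:doubling}, and let $\Psi$ be as in \eqref{eq:normalized}. If $\eps_0$ is small, then there is a virtually nilpotent subgroup $N\subset\Gamma$ such that
\[
\sum_{\gamma\in N}\int_{\Mt}\Psi^2\,(\gamma\Psi)^2d\mu\geq c.
\]
\end{lemma}
\begin{proof}
We may assume that $\|\Psi\|_0\geq0.99$. Put $a=\frac1{100}V^{-1/2}$ and $b=(K/V)^{1/2}$, and let
\[
U=\{\Psi>a\},\qquad\Psi_1=\bigl(\min\{\Psi,b\}-a\bigr)_+.
\]
Then $\mu(U)\leq V$. Since $[\Psi]\leq1$, the set $U$ has at most $10^4V$ points over each point of $M$. The function $(\Psi-b)_+$ is nonzero on a set of measure at most $V/K$, so Lemma \ref{lem:doubling} gives $\|(\Psi-b)_+\|_0\leq0.01$. Subtracting $a$ changes the norm by at most $0.01$. Hence $\|\Psi_1\|_0\geq0.97$.

Consider the products $\Psi_1\cdot\gamma\Psi_1$, which vanish outside $U\cap\gamma U$. Each has squared norm at most $b^2=K/V$, and
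\[
\sum_\gamma\|\Psi_1\cdot\gamma\Psi_1\|_0^2=\int_M[\Psi_1]^4d\mu\geq\frac34,\qquad\sum_\gamma\E_0(\Psi_1\cdot\gamma\Psi_1)\leq4\theta.
\]
Let $\Sigma$ be the set of $\gamma$ with $\mu(U\cap\gamma U)>V/K$. By Lemma \ref{lem:doubling}, the terms with $\gamma\notin\Sigma$ contribute at most $4\cdot10^{-4}$ to the first sum. So $|\Sigma|\geq V/(2K)$. On the other hand $\sum_\gamma\mu(U\cap\gamma U)\leq10^4V^2$. As $K$ depends only on $n$, we conclude that
\[
cV\leq|\Sigma|\leq CV,\qquad\sum_{\gamma\in\Sigma}\mu(U\cap\gamma U)\geq cV^2.
\]

By averaging over $M$, there is a point $y\in\Mt$ for which the set $F=\{x\in\Gamma:xy\in U\}$ satisfies $\sum_{\gamma\in\Sigma}|F\cap\gamma F|\geq cV^2$. Since $|F|\leq CV$, the Cauchy--Schwarz inequality gives $E(\Sigma,F)\geq cV^3$. Theorem \ref{thm:BGT} now provides a virtually nilpotent subgroup $N$ and a subset $\Sigma'\subset\Sigma$, contained in one left coset of $N$, with $|\Sigma'|\geq cV$.

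The function $\sum_{\gamma\in\Sigma'}1_{\gamma U}$ has integral at least $cV^2$ over $U$. By the Cauchy--Schwarz inequality again,
\[
\sum_{\gamma,\gamma'\in\Sigma'}\mu(\gamma U\cap\gamma'U)\geq cV^3.
\]
Here $\gamma^{-1}\gamma'\in N$, and each element of $N$ arises at most $CV$ times. So $\sum_{\gamma\in N}\mu(U\cap\gamma U)\geq cV^2$. The lemma follows because $\Psi^2\geq10^{-4}/V$ on $U$.
\end{proof}

The constant in Lemma \ref{lem:coset} depends only on $n$, while $\theta$ can be made as small as we like. This allows us to pass from a definite part of $M$ to almost all of it.

\begin{proposition}\label{prop:margulis}
Suppose that $\ison_1(g)\geq1$ and that \eqref{eq:standing} holds with $\eps$ small enough, depending on $n$. Then there is a connected open set $\Omega\subset M$ with smooth boundary such that
\[
|\Omega^c|+|\partial\Omega|\leq C\eps^{1/48}|M|
\]
and the image of $\pi_1(\Omega)$ in $\Gamma$ is virtually nilpotent.
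\end{proposition}
\begin{proof}
Let $\pi:\widehat M=N\backslash\Mt\to M$ be the covering associated with the group $N$ of Lemma \ref{lem:coset}. The function $q=\sum_{\gamma\in N}(\gamma\Psi)^2$ descends to a compactly supported Lipschitz function on $\widehat M$. Its sum over each fiber of $\pi$ is at most one, and for some $c_0=c_0(n)>0$ we have
\[
\int_{\widehat M}q^2d\mu\geq c_0,\qquad\int_{\widehat M}|\nabla q|\,d\mu\leq2\theta^{1/2}.
\]
The maximum of $q$ over the fiber therefore has integral at least $c_0$ over $M$. So it exceeds $c_0/2$ on a set $G\subset M$ with $\mu(G)\geq c_0/2$.

Smooth $q$ slightly and choose a regular value in $(c_0/8,c_0/4)$ by the coarea formula. The corresponding superlevel set is a smooth precompact open set $\widehat E\subset\widehat M$ with
\[
G\subset\pi(\widehat E),\qquad|\partial\widehat E|\leq C\theta^{1/2}|M|.
\]
The set $\pi(\partial\widehat E)$ is a compact immersed hypersurface. Applying the coarea formula to a smoothing of the distance to it, we find a thin closed neighborhood with smooth boundary whose volume and boundary area are at most $C\theta^{1/2}|M|$. By Lemma \ref{lem:cheeger}, the complement of this neighborhood has a component $\Omega$ with $|\Omega^c|+|\partial\Omega|\leq C\theta^{1/2}|M|$. For small $\eps$, this component meets $G$.

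Since $\Omega$ avoids $\pi(\partial\widehat E)$, the set $\widehat E\cap\pi^{-1}(\Omega)$ is a union of components of $\pi^{-1}(\Omega)$. It is nonempty and precompact, so it is a finite covering of $\Omega$. Hence a subgroup of finite index in $\pi_1(\Omega)$ maps into a conjugate of $N$.
\end{proof}

\section{Stability}

We can now prove the results stated in the introduction. We need one more lemma, which is proved in Section \ref{app:hull}. Mean curvature is taken with respect to the outward normal, so that it is positive for a Euclidean ball.

\begin{lemma}\label{lem:hull}
Suppose that $\ison_1(g)\geq1$. Let $Z_*\neq\emptyset$ be a compact smooth domain with $|Z_*|+|\partial Z_*|\leq\eta|M|$, where $\eta\leq\frac1{100}$. Then $Z_*$ lies in the interior of a compact smooth domain $Z$ with $|Z|\leq4\eta|M|$ whose boundary has mean curvature $H\geq\frac18$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:decomposition}]
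After scaling we may assume that $\Lambda=1$. The metric $g'$ of Theorem \ref{thm:L1} has $\ison_1(g')\geq2^{-n}$. So a fixed multiple of $g'$ satisfies the hypotheses of Proposition \ref{prop:margulis}, with $C\eps$ in place of $\eps$. This gives a set $\Omega$ satisfying (b), with $|\Omega^c|_g+|\partial\Omega|_g\leq C\eps^{1/48}|M|_g$. If $\Omega=M$ we take $Z=\emptyset$. Otherwise we apply Lemma \ref{lem:hull} to $Z_*=\Omega^c$ and the metric $g$. This proves (a).

For (c), let $u$ be a smooth function on $Z$. Since $|Z|\leq\frac12|M|$, the coarea formula and the definition of $\ison_1$ give $\int_Zu^2\leq\int_Z|\nabla u^2|+\int_{\partial Z}u^2$. Hence
\[
\int_Zu^2\leq4\int_Z|\nabla u|^2+2\int_{\partial Z}u^2.
\]
With $a_n=4(n-1)/(n-2)$, it follows that
\[
\int_Z\bigl(a_n|\nabla u|^2+R_gu^2\bigr)+\frac18\int_{\partial Z}u^2\geq\Bigl(\frac1{16}-\eps\Bigr)\int_Zu^2.
\]
On each component of $Z$, let $u>0$ be the first eigenfunction of this quadratic form. For $\eps<\frac1{16}$ it satisfies $-a_n\Delta u+R_gu>0$ in $Z$, and on the boundary
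\[
a_n\partial_\nu u+2Hu=\bigl(2H-\tfrac18\bigr)u>0.
\]
These two inequalities say that $u^{4/(n-2)}g$ has positive scalar curvature and strictly mean convex boundary.
\end{proof}

\begin{lemma}\label{lem:class}
Let $M^n$ be closed, connected and oriented. Let $\Omega$ and $Z\neq M$ be smooth domains, open and compact respectively, with $\Omega^c\subset\operatorname{int}Z$. Suppose that $Z$ has a metric of positive scalar curvature with strictly mean convex boundary. Let $\Gamma_1,\dots,\Gamma_k$ be the images in $\Gamma=\pi_1(M)$ of the fundamental groups of the components of $\Omega$. Then the class of $M$ in $H_n(\Gamma;\Q)$ lies in the sum of the images of the groups $H_n(\Gamma_j;\Q)$.
\end{lemma}
\begin{proof}
Using a mapping cylinder, choose a complex $B=K(\Gamma,1)$ which contains the disjoint union $B_0$ of the complexes $K(\Gamma_j,1)$ as a subcomplex. After a homotopy, the classifying map $u:M\to B$ sends the closure of $M\setminus Z$ into $B_0$. By excision, the image of $u_*[M]$ in $H_n(B,B_0;\Q)$ is $u_*[Z,\partial Z]$. It suffices to show that this class vanishes.

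The map $u$ extends to a map from the double of $Z$ to the double $B\cup_{B_0}B$. The latter is aspherical, since it is a graph of aspherical spaces with $\pi_1$-injective edge spaces. By Theorems \ref{thm:double} and \ref{thm:inessential}, the fundamental class of the double of $Z$ maps to zero in $H_n(B\cup_{B_0}B;\Q)$. Now pass to homology relative to the second copy of $B$. By excision this group is $H_n(B,B_0;\Q)$, and the class becomes $u_*[Z,\partial Z]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:essential}]
If $M$ admits a metric of positive scalar curvature, its class is zero by Theorem \ref{thm:inessential}. Otherwise apply Theorem \ref{thm:decomposition} with $\Lambda=\ison_1(g)$, and then Lemma \ref{lem:class}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aspherical}]
Let $M'$ be $M$ if $M$ is orientable, and its orientation cover otherwise. Since $M'$ is aspherical, its class in $H_n(\pi_1(M');\Q)$ is nonzero. By Theorem \ref{thm:inessential}, neither $M'$ nor $M$ admits a metric of positive scalar curvature.

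Apply Theorem \ref{thm:decomposition} to $M$, and lift $\Omega$ and $Z$ to $M'$. By Lemma \ref{lem:class}, some virtually nilpotent subgroup $\Gamma_0\subset\pi_1(M')$ has $H_n(\Gamma_0;\Q)\neq0$. The covering $\Gamma_0\backslash\Mt$ is then a connected $n$-manifold with nonzero $n$-th homology, so it is compact. Thus $\Gamma_0$ has finite index, and $\pi_1(M)$ is virtually nilpotent.

The group $\pi_1(M)$ is also finitely generated and torsion free, so it is the fundamental group of an infranilmanifold \cite{Dek}. That manifold is homotopy equivalent to $M$. It is homeomorphic to $M$ by Farrell--Hsiang \cite{FH} if $n\geq5$, by Freedman--Quinn \cite[Section 11.5]{FQ} if $n=4$, and by geometrization if $n=3$.
\end{proof}

\begin{remark}\label{rem:spin}
Suppose that $M$ is spin and that $\Gamma$ embeds coarsely in a Hilbert space. Then Theorem \ref{thm:inessential} is needed only for maps from spin manifolds to the classifying spaces of $\Gamma$ and $\Gamma*_{\Gamma_0}\Gamma$. The second group also embeds coarsely in a Hilbert space \cite{DG}, so both satisfy the strong Novikov conjecture \cite{STY}. The required vanishing is then a theorem of Rosenberg \cite{Ros}. In this case Theorems \ref{thm:aspherical} and \ref{thm:essential} do not depend on \cite{OAI}.
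\end{remark}

\section{Appendix}

\subsection{The forced Ricci--DeTurck flow}\label{app:flow}
\begin{proof}[Proof of Lemma \ref{lem:flow}]
Write $k=g_t-g$. All norms and derivatives below are those of $g$. As long as $|k|\leq\frac12$, Shi's formula \cite[Lemma 2.1]{Shi} puts \eqref{eq:flow} in the form
\[
\partial_tk=s\bigl(g_t^{ij}\nabla_i\nabla_jk+\mathcal Q+\mathcal R\bigr)+\delta h,\qquad|\mathcal Q|\leq C|\nabla k|^2,\quad|\mathcal R|\leq C|\Rm_g|.
\]
This system is strictly parabolic. Choose $s$ so small that $s|\mathcal R|\leq\delta$. While $|k|$ is below a dimensional constant, the gradient term absorbs $\mathcal Q$, and we have
\[
\bigl(\partial_t-s\,g_t^{ij}\nabla_i\nabla_j\bigr)|k|^2\leq4\delta|k|.
\]
For small $\delta$ the maximum principle gives $|k|\leq2\delta t$ for as long as the solution exists.

Let $p=2(n+2)$, and take $L^p$ norms over $M\times[0,t_0]$, where $t_0\leq1$ is any time up to which the solution exists. Since $k$ vanishes at time zero, the Euclidean parabolic $L^p$ estimate, applied in small normal coordinate balls, gives
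\[
\|\nabla^2k\|_p\leq C\bigl\|(s^{-1}\partial_t-\Delta)k\bigr\|_p+C_g\|k\|_p.
\]
Here the leading constant depends only on $n$. We also have $\|\nabla k\|_{2p}^2\leq C\|k\|_\infty\|\nabla^2k\|_p$ by \cite[Section 12]{Ham}. The equation therefore yields
\[
\|\nabla^2k\|_p\leq C\delta\|\nabla^2k\|_p+C_g.
\]
If $\delta=\delta(n)$ is small, this bounds $\|\nabla^2k\|_p$ and $\|\partial_tk\|_p$ independently of $h$ and $t_0$. The parabolic Sobolev embedding gives the stated H\"older bounds. Schauder estimates then bound all higher derivatives on each interval where $h$ is constant, so the solution extends to $[0,1]$.
\end{proof}

\subsection{Smooth mean convex hulls}\label{app:hull}
The domain in Lemma \ref{lem:hull} comes from a hypersurface of prescribed mean curvature, which may be singular when $n\geq8$. We smooth it from the inside, following an idea of Gromov \cite{Gr14b}.

\begin{proof}[Proof of Lemma \ref{lem:hull}]
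Enlarge $Z_*$ by thin collars to obtain compact smooth domains $Z_0$ and $Z_1$, each containing the previous one in its interior, with $|Z_1|+|\partial Z_1|\leq2\eta|M|$. Let $Y$ be a smooth vector field with $|Y|\leq1$ which equals the outward unit normal on $\partial Z_0$. Choose a smooth function $\kappa\geq\frac12$ with $\kappa=\frac12$ outside $Z_1$ and $\kappa>\dive Y$ on $Z_0$. Let $E$ minimize
\[
|\partial E|-\int_E\kappa\,dV
\]
among sets of finite perimeter with $|E\setminus Z_1|\leq\frac14|M|$.

The divergence theorem gives $|\partial(E\cup Z_0)|\leq|\partial E|+\int_{Z_0\setminus E}\dive Y$. By minimality, $E$ contains $Z_0$ up to a null set. Comparison with $Z_1$ and the bound on $\ison_1$ give
\[
|E|\leq|\partial E|\leq|\partial Z_1|+\tfrac12|E|.
\]
Thus $|E|\leq4\eta|M|$, and the constraint is inactive. We use the standard regularity theory for such minimizers \cite{Mag}. We may take $E$ to be open, and its boundary has mean curvature $\kappa$ at regular points. A boundary point which is touched by a ball contained in $E$ is regular, because its tangent cones are area minimizing and lie on one side of a hyperplane.

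Let $d=\dist(\cdot,M\setminus E)$. Choose $t>0$ so small that $d>4t$ on $Z_*$ and $3t\sup|\Ric|<\frac1{20}$, and let $\mathcal A=\{t\leq d\leq3t\}$. Given $x\in\mathcal A$, a nearest point $y\in\partial E$ is regular. Near $y$, bend $\partial E$ slightly outward, keeping it tangent at $y$ and keeping its mean curvature there above $\frac9{20}$. Then $x$ is not a focal point of the new hypersurface. The normal distance $b$ from it is smooth near $x$, with $b\geq d$, $b(x)=d(x)$ and $|\nabla b|=1$. The Riccati equation gives $\Delta b(x)<-\frac25$.

Add $\dist(x,\cdot)^4$ to $b$, restrict to a small ball $B$ about $x$, and subtract a small constant. We obtain a smooth function on $\overline B$ with $b(x)<d(x)$, with $b>d$ near $\partial B$, and with
\[
b>d-\tfrac t4,\qquad\tfrac12\leq|\nabla b|\leq\tfrac32,\qquad\tr_{(\nabla b)^\perp}\nabla^2b\leq-\tfrac13.
\]
Choose finitely many such functions $b_j$, on balls $B_j$, so that the sets $\{b_j<d\}$ cover $\mathcal A$. Let $\chi_j$ be a cutoff function, supported in $B_j$, which equals one near $\{b_j\leq d\}$. For $r>0$ define, near $\mathcal A$,
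\[
b_r=-r\log\sum_j\chi_je^{-b_j/r},\qquad p_j=\chi_je^{(b_r-b_j)/r}.
\]
The weights $p_j$ sum to one, and $|b_r-d|<t/2$ on $\mathcal A$ for small $r$. Terms containing derivatives of the $\chi_j$ are exponentially small as $r\to0$. Up to such terms,
\[
\nabla b_r=\sum_jp_j\nabla b_j,\qquad\nabla^2b_r=\sum_jp_j\nabla^2b_j-\frac1r\Bigl(\sum_jp_j\,db_j\otimes db_j-db_r\otimes db_r\Bigr).
\]
Let $T$ be a hyperplane orthogonal to $\nabla b_r$, and let $z_j$ be the length of the projection of $\nabla b_j$ to $T$. Then $\tr_T\nabla^2b_j\leq-\frac13+C'z_j$, where $C'$ does not depend on $r$. Therefore, for small $r$,
\[
\tr_T\nabla^2b_r\leq-\frac13+\sum_jp_j\Bigl(C'z_j-\frac{z_j^2}r\Bigr)+o(1)\leq-\frac14,\qquad|\nabla b_r|\leq2.
\]
Choose a regular value $t'\in(\frac32t,\frac52t)$ of $b_r$. The domain
\[
Z=\{d\geq3t\}\cup\{x\in\mathcal A:b_r(x)\geq t'\}
\]
lies in $E$ and contains $Z_*$ in its interior. Its boundary is smooth, with mean curvature $-\tr_T\nabla^2b_r/|\nabla b_r|\geq\frac18$.
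\end{proof}

\end{document}
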